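# Multiple unstable directions force absolutely continuous stable fibres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a skew product with a one-dimensional expanding base and one-dimensional contracting fibres, together with a Gibbs measure. We prove that either the jet of the unstable manifold is almost surely determined by the point, or the stable conditional measure on every fibre is absolutely continuous. No transversality or genericity is assumed, and the base may be a Cantor set of arbitrarily small dimension. For Mihailescu's skew products with overlaps we obtain the exact dimension of every fibre and an exact criterion for positive length. When the length is positive, we compute the dimension of the set of unstable directions at almost every point. We also answer a question of Leclerc and Ren: an area-expanding analytic solenoidal attractor is either a graph or has an absolutely continuous SRB measure.

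## 1. Introduction

### 1.1 Previous results

Mihailescu [M] constructed hyperbolic skew products over thin Cantor sets in which different prehistories of a point have different unstable directions. He found in each fibre a Cantor set of points with at least two unstable directions, and gave bounds for the stable dimension. Further upper estimates are in [MSt].

The strongest related results known to us are the following.

- **Typical parameters.** Mihailescu and Urbański [MU] proved Bowen's formula for the fibres, for almost every parameter in a transversal family. Positive measure or absolute continuity for typical systems was proved by Tsujii [T], Biebler [B], and Galli, Passaglia and Ulliana [GPU].
- **Interval base with transversality.** Rams [Ra] proved absolute continuity of the SRB measure under area expansion and transversality.
- **Analytic systems over the circle.** Ren [Re] computed the dimension of the attractor and SRB measure of $(bx,\lambda y+\phi(x))$ for every analytic $\phi$. Leclerc and Ren [LR] proved Fourier decay for general analytic skew products. They ask in [LR, §1.1] whether area expansion implies absolute continuity whenever the attractor is not a graph.
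- **Thin sets of directions.** Cohen, Shmerkin, Wang and Zakharov [CSWZ], building on Orponen and Shmerkin [OS], proved Marstrand's dimension formula for uniformly perfect measures of directions. That theorem does not give absolute continuity.

Our main new conclusion is absolute continuity for individual systems and for every fibre, whatever the dimension of the base.

### 1.2 Setting

Let $D\subset\mathbb R$ be a finite union of disjoint compact intervals, $Y$ a compact interval, $\mathcal A$ a finite alphabet, and $r\ge1$ an integer. For $i\in\mathcal A$ take $C^{r+1}$ maps
$$\tau_i:D\to D,\qquad \varphi_i:D\times Y\to Y.$$
Assume that each $\tau_i$ is an injective contraction with $\tau_i'\ne0$, and that $0<|\partial_y\varphi_i|<1$. Assume that the attractor $J$ of $\{\tau_i\}$ is not a single point.

For a word $v=v_1\dots v_n$ put $\tau_v=\tau_{v_n}\circ\dots\circ\tau_{v_1}$. Define $\Phi_\emptyset(x,y)=y$ and $\Phi_{iv}(x,y)=\varphi_i(x,\Phi_v(\tau_ix,y))$. For $\omega\in\Sigma=\mathcal A^{\mathbb N}$ put
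$$\gamma_\omega(x)=\lim_n\Phi_{\omega|n}(x,y),\qquad \Lambda_x=\{\gamma_\omega(x):\omega\in\Sigma\},$$
$$Z(x,\omega)=\gamma_\omega(x),\qquad \mathbf j(x,\omega)=(\gamma_\omega(x),\gamma'_\omega(x),\dots,\gamma^{(r)}_\omega(x)).$$

For a skew product $f(x,y)=(g(x),G(x,y))$, the $\tau_i$ are the inverse branches of $g$ and $\varphi_i(x,y)=G(\tau_ix,y)$. The sets $\Lambda_x$, $x\in J$, are the fibres of the invariant set $\Lambda$. The prehistories of $(x,y)$ are the $\omega$ with $\gamma_\omega(x)=y$. The graphs of the $\gamma_\omega$ are the unstable manifolds, so the unstable directions are the slopes $\gamma'_\omega(x)$.

Gibbs measures are described by Hölder *weights* $\pi_i:J\to(0,1)$ with $\sum_i\pi_i=1$. Define $P_x$ on $\Sigma$ by $P_x[iv]=\pi_i(x)P_{\tau_ix}[v]$. Let $\mu_x$ be the law of $\gamma_\omega(x)$ under $P_x$. There is a unique probability measure $m$ with $m=\sum_i(\tau_i)_*(\pi_im)$. The measure $\mathbb P=m(dx)P_x(d\omega)$ is invariant and ergodic for $F(x,\omega)=(\tau_{\omega_1}x,\sigma\omega)$, where $\sigma$ is the shift, because it is a factor of a two-sided Gibbs measure [Bo]. Set
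$$h=-\!\int\!\log\pi_{\omega_1}(x)\,d\mathbb P,\qquad \chi_s=-\!\int\!\log|\partial_y\varphi_{\omega_1}(x,Z\circ F)|\,d\mathbb P,\qquad \chi_u=-\!\int\!\log|\tau'_{\omega_1}(x)|\,d\mathbb P.$$

Finally, let $\lambda_v=\max|\partial_y\Phi_v|$, $\kappa_v=\max|\tau_v'|$, and
$$\mathcal P(s,u)=\lim_n\frac1n\log\sum_{|v|=n}\lambda_v^s\kappa_v^u.$$
Define $t_*$ by $\mathcal P(t_*,0)=0$. If $t_*>1$, define $d_*>0$ by $\mathcal P(1+d_*,d_*)=0$.

### 1.3 Results

**Theorem A.** Suppose that $\mathbf j$ is not $\mathbb P$-almost surely a function of $(x,Z)$. Then for every $x\in J$ the measure $\mu_x$ is equivalent to Lebesgue measure on $\Lambda_x$.

Say that **condition $(T_r)$** holds if $\omega\mapsto\mathbf j(x,\omega)$ is injective for every $x\in J$. Condition $(T_1)$ is Mihailescu's property that different prehistories of a point have different unstable directions.

**Theorem B.** Assume $(T_r)$. The following hold for every $x\in J$.

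1. The measure $\mu_x$ is exact dimensional, of dimension $\min\{1,h/\chi_s\}$. If $h>\chi_s$, it is equivalent to Lebesgue measure on $\Lambda_x$.
2. $\dim_H\Lambda_x=\dim_B\Lambda_x=\min\{1,t_*\}$.
3. If $t_*>1$, then $\Lambda_x$ has positive length, and Lebesgue-almost every point of it has continuum many prehistories. If also $r=1$, the set of unstable directions at almost every point of $\Lambda_x$ has Hausdorff dimension exactly $d_*$.

Mihailescu's family is defined as follows; we make its smallness conditions explicit. Let $0<\alpha\le10^{-3}$. Let $I_1,I_2$ be compact intervals within distance $\alpha^2$ of $\frac12$ and $1-\alpha$ respectively. Let $g$ be $C^2$, with $g'\ge10$, mapping each $I_i$ onto $[0,1]$. With $I_{ij}=I_i\cap g^{-1}I_j$, put
$$G(x,y)=\begin{cases}\psi_1(x)+s_1y,&x\in I_{11},\\ \psi_2(x)+s_2y,&x\in I_{21},\\ \psi_3(x)-s_3y,&x\in I_{12},\\ s_4y,&x\in I_{22}.\end{cases}$$
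Here $|s_i-\frac12|\le\alpha^2$, and $\psi_1,\psi_2,\psi_3$ are $C^2$ functions that are $\alpha^2$-close in $C^1$ to $x$, $1-x$ and $1$. We take $D=I_1\cup I_2$ and $Y=[-1,2]$. When the fibre $[0,1]$ used in [M] is preserved, it gives the same set $\Lambda$.

**Theorem C.** For every map in this family, $t_*$ is the value of $t$ at which $\begin{pmatrix}s_1^t&s_2^t\\ s_3^t&s_4^t\end{pmatrix}$ has spectral radius one. Moreover:

1. The stable dimension at every point of $\Lambda$ equals $\min\{1,t_*\}$.
2. If $s_2s_3\le(1-s_1)(1-s_4)$, every fibre has length zero.
3. If $s_2s_3>(1-s_1)(1-s_4)$, every fibre has positive length. At Lebesgue-almost every point of every fibre, the unstable directions form a set of Hausdorff dimension $d_*>0$.

Part 1 replaces the bounds of [M] by a formula. In the range of part 3, a Cantor set of points with two directions is replaced by a set of full measure with a positive-dimensional set of directions. For example, if all $s_i=s>\frac12$ and $g'\equiv\beta$, then $d_*=\log(2s)/\log(\beta/s)$.

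Theorem C also corrects [M]. Theorem 5(a) and Corollary 2(a) there assert that the stable dimension is always less than one. This fails when $t_*\ge1$. In particular, when all $s_i=\frac12$, every fibre has dimension one and length zero. We use no result of [M].

**Theorem D.** Let $f(x,y)=(g(x),G(x,y))$ be a real analytic map of $\mathbb T\times Y$ into itself, with $|g'|>1$ and $0<|\partial_yG|<1$. If its attractor is not a single graph, then $(T_r)$ holds for some $r$, so Theorem B applies. In particular, the SRB measure $\mu$ is then absolutely continuous whenever $\int\log|\det Df|\,d\mu>0$.

This answers the question of Leclerc and Ren, and extends Ren's formula for the stable dimension to nonlinear maps. The first assertion is a nonlinear counterpart of [RS, Theorem A].

### 1.4 Method

We observe a random unstable curve through Gaussian noise of decreasing size, as in stochastic localization [E]. At most scales, its jet is almost independent of its fine position. Moving $x$ shears position against jet. This forces the distribution of position to be locally flat unless the jet is already known. The mechanism is inspired by the high entropy method of Einsiedler and Katok [EK].

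We then multiply these gains across scales, as Varjú [V] and Kittle [K] do for self-similar measures. Three auxiliary arguments follow known patterns: the decoding in §5 (compare [FH]), equivalence with Lebesgue measure (compare [MS]), and the passage from positive length to interior in §6 (compare [S]).

## 2. Preliminaries

Positive constants $c,C$ depend on the system and the weights, and may change from line to line. Let $\theta<1$ bound all contraction ratios. We use three standard estimates.

- **(D1)** The functions $\Phi_v(\cdot,y)$ are uniformly bounded in $C^{r+1}$. Hence the $\gamma_\omega$ are uniformly bounded in $C^{r,1}$, and $\|\gamma_{v\omega}-\gamma_{v\omega'}\|_{C^r}\le C\lambda_v^{1/(r+1)}$ by interpolation.
- **(D2)** The functions $\log|\partial_y\Phi_v|$ and $\log|\tau_v'|$ are uniformly Lipschitz. Hence $|\partial_y\Phi_v|\asymp\lambda_v$, $\lambda_{uv}\asymp\lambda_u\lambda_v$, $\kappa_{uv}\asymp\kappa_u\kappa_v$, and $|\tau_vx-\tau_vx'|\asymp\kappa_v|x-x'|$.
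- **(D3)** $|\log(dP_x/dP_{x'})|\le C|x-x'|^c$.

For (D1), induct on the order of the derivative: in the differentiated recursion for $\Phi_{iv}$, the highest derivative has coefficient of modulus at most $\theta$. Estimates (D2) and (D3) follow by summing geometric series.

The $F$-orbits of $(x,\omega)$ and $(x',\omega)$ are asymptotic. So by (D3), for *every* $x\in J$ and $P_x$-almost every $\omega$, the orbit equidistributes to $\mathbb P$. In particular,
$$P_x[\omega|n]=e^{-hn+o(n)},\qquad\lambda_{\omega|n}=e^{-\chi_sn+o(n)},\qquad\kappa_{\omega|n}=e^{-\chi_un+o(n)}.\tag{1}$$

If $V$ is a finite set of words whose cylinders partition $\Sigma$, then
$$\mu_x=\sum_{v\in V}P_x[v]\;\Phi_v(x,\cdot)_*\mu_{\tau_vx}.\tag{2}$$
We write $V(\rho)$ for the partition obtained by stopping as soon as $\lambda_v\le\rho$. Its words satisfy $\lambda_v\asymp\rho$.

Put $m_v=(\tau_v)_*(P_\xi[v]\,dm(\xi))$. Stationarity gives $m_v=\sum_im_{iv}$.

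**Lemma 1.** For $x\in\mathbb R$ and $0<\varepsilon,\rho\le1$, we have $m(B(x,\varepsilon\rho))\le C\varepsilon^c\,m(B(x,\rho))$.

*Proof.* Write $m$ as a sum of measures $m_v$ with $c\rho\le\operatorname{diam}\tau_vJ\le\rho/2$. The support of $m$ is $J$, which is not a point. So by (D2) and (D3) there is $c_0\in(0,\frac12)$ such that $B(x,c_0\rho)$ carries at most the fraction $1-c_0$ of each such $m_v$. Those $m_v$ that charge this ball are supported in $B(x,\rho)$. Thus $m(B(x,c_0\rho))\le(1-c_0)m(B(x,\rho))$. Iterate. ∎

Differentiating $\gamma_{i\omega}(x)=\varphi_i(x,\gamma_\omega(\tau_ix))$ gives a triangular system for the jets, with nonzero diagonal. Therefore
$$\mathbf j(\tau_ix,\omega)=\beta_{i,x}(\mathbf j(x,i\omega))\tag{3}$$
for uniformly Lipschitz maps $\beta_{i,x}$. We extend them to $\mathbb R^{r+1}$ with a common Lipschitz constant $C_0\ge2$. By (3), it suffices to check $(T_r)$ on pairs with different first letters.

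**Lemma 2.** Under the hypothesis of Theorem A, there are $c_1>0$ and sets $\mathcal E_\rho\subset J\times\Sigma$, with $\mathbb P(\mathcal E_\rho)\to1$ as $\rho\to0$, such that almost surely
$$\sup_{\mathbf a\in\mathbb R^{r+1}}\mathbb P\big(\mathcal E_\rho\cap\{|\mathbf j-\mathbf a|\le\rho\}\,\big|\,x,Z\big)\le C\rho^{c_1}.$$

*Proof.* Consider the conditional entropies $h_0=H(\omega_1\mid x,Z)$ and $h_1=H(\omega_1\mid x,\mathbf j)$. Given $x$ and $\omega|k$, the sequence $\sigma^k\omega$ has law $P_{\tau_{\omega|k}x}$, and $Z$ and $Z\circ F^k$ determine each other. Hence the conditional probability of the observed prefix satisfies
$$\mathbb P([\omega|n]\mid x,Z)=\prod_{k<n}\mathbb P([\omega_1]\mid x,Z)\circ F^k.$$
By (3), the same holds with $\mathbf j$ in place of $Z$. So the mutual information of $\omega|n$ and $\mathbf j$ given $(x,Z)$ is $n(h_0-h_1)$. If $h_0=h_1$, then $\omega$ and $\mathbf j$ are conditionally independent. Since $\mathbf j$ is a function of $(x,\omega)$, it would be a function of $(x,Z)$. Thus $h_1<h_0$.

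By approximating the conditional law of $\omega_1$ given $(x,\mathbf j)$, choose a Lipschitz probability vector $(q_i(x,\mathbf a))_i$, bounded away from zero, with $-\int\log q_{\omega_1}(x,\mathbf j)\,d\mathbb P<h_0$. Put $q^{(n)}=\prod_{k<n}q_{\omega_1}(x,\mathbf j)\circ F^k$. By the ergodic theorem, for some $c>0$ the sets
$$\mathcal E^n=\{\mathbb P([\omega|n]\mid x,Z)\le e^{-cn}q^{(n)}\}$$
have probability tending to one.

Fix $x$ and $\mathbf a$. Run the chain that moves from $(x,\mathbf a)$ to $(\tau_ix,\beta_{i,x}\mathbf a)$ with probability $q_i(x,\mathbf a)$. It defines a probability vector $q^{\mathbf a}$ on $\mathcal A^n$. If $|\mathbf j(x,\omega)-\mathbf a|\le C_0^{-n}$, the error after $k$ steps along $\omega$ is at most $C_0^{k-n}$. Therefore $q^{(n)}(x,\omega)\le Cq^{\mathbf a}(\omega|n)$.

Summing over prefixes, the conditional probability of $\mathcal E^n\cap\{|\mathbf j-\mathbf a|\le C_0^{-n}\}$ is at most $Ce^{-cn}$. Take $\mathcal E_\rho=\mathcal E^n$ with $n=\lfloor\log(1/\rho)/\log C_0\rfloor$. ∎

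## 3. Flatness for random polynomials

In this section constants depend only on $r$. Let $\omega$ be a random element with law $P$. Let $p$ be a real polynomial of degree at most $r$, and let $L$ be a label. Both are functions of $\omega$ taking finitely many values.

**Smoothing.** Let $N$ be independent of $\omega$, with density $k(s)=1/(\pi\cosh s)$. Put
$$W_x=p(x)+N,\qquad U=(U_1,U_2)=\Big(\frac{k'}k(N),\frac{k''}k(N)\Big).$$
Then $|U_1|,|U_2|\le1$ and $\mathbb EU_2=0$. Also $|k'''|\le Ck$.

Suppose $\mathcal G$ is a $\sigma$-algebra with $N$ independent of $(\mathcal G,p)$. Let $\varrho$ be the conditional density of $W_x$ given $\mathcal G$. Bayes' formula gives
$$\mathbb E[U\mid\mathcal G,W_x]=A(W_x),\qquad A=(A_1,A_2)=(\varrho'/\varrho,\ \varrho''/\varrho).\tag{4}$$
We have $A_1'=A_2-A_1^2$, and $A$, $A'$, $A_1''$ are bounded by absolute constants.

Our aim is to bound the conditional Fisher information
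$$\mathcal I(x)=\mathbb E\big[\mathbb E[U_1\mid L,W_x]^2\big].$$

**Observations.** Let $Q$ be a nonnegative quadratic form on polynomials of degree at most $r$. An *observation of precision $Q$* is $O=\mathsf Bp+\mathbf g$. Here $\mathsf B$ is linear, $|\mathsf Bq|^2=Q(q)$, and $\mathbf g$ is a standard Gaussian vector independent of everything else.

Up to an isometry and coordinates of pure noise, $O$ depends only on $Q$. Joining observations with independent noises adds their precisions. Hence
$$M(x,Q)=\mathbb E\big|\mathbb E[U\mid L,O,W_x]\big|^2\in[0,2]$$
is nondecreasing in $Q$. We use the forms
$$Q_{x,t}(q)=\sum_{l=1}^r\big(t^lq^{(l)}(x)/l!\big)^2.$$
For $K\ge1$ and $|x'-x|\le t$ they satisfy
$$K^2Q_{x,t}\le Q_{x,Kt}\le K^{2r}Q_{x,t},\qquad Q_{x',t}\asymp Q_{x,t},\qquad |q(x')-q(x)|\le C\frac{|x'-x|}{t}Q_{x,t}(q)^{1/2}.\tag{5}$$

Let $K$ be a power of two, large in terms of $r$. Define
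$$\operatorname{def}(x,t)=M(x,Q_{x,Kt})-M(x,Q_{x,t/K})\ge0.$$
By telescoping, for every $x$,
$$\sum_{t\in2^{\mathbb Z}}\operatorname{def}(x,t)\le4\log_2K.\tag{6}$$

Given $x$ and $t$, let $O$ have precision $Q_{x,t}$. Take $\mathcal G=\sigma(L,O)$ in (4), and put $\mathfrak c=A_1(W_x)^2-A_2(W_x)$. Let $\tilde p$ be a conditionally independent copy of $p$ given $(\mathcal G,W_x)$. For $0<\varepsilon<1$ define
$$S_\varepsilon(x,t)=\mathbb E\big[1_{\{\mathfrak c>\varepsilon\}}\,Q_{x,t}(\tilde p-p)\big].$$
Both $O-\mathsf Bp$ and $O-\mathsf B\tilde p$ are standard Gaussian. So
$$\mathbb E\big[Q_{x,t}(\tilde p-p)^2\big]\le C,\qquad S_\varepsilon\le C.\tag{7}$$

**Lemma 3.** Let $0<\varepsilon_2<\varepsilon_1\le1$. Suppose that the pairwise distances of $x_0=x,x_1,\dots,x_r$ lie in $[\varepsilon_2t,\varepsilon_1t]$. Then
$$S_\varepsilon(x,t)\le\frac C{\varepsilon^2}\Big(\varepsilon_1^2+\varepsilon_2^{-2r}\Big(K^{-1}+\sum_{l=0}^r\operatorname{def}(x_l,t)^{1/2}\Big)\Big).$$

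*Proof.* Write $Q=Q_{x,t}$ and $W=W_x$. Fix $x'\in\{x_1,\dots,x_r\}$ and write $W'=W_{x'}$. Let $A^*$ be the function in (4) for $x'$, with the same $\mathcal G$. Put $R=A(W)-A^*(W')$. We first prove
$$\mathbb E|R|^2\le C\big(K^{-1}+\operatorname{def}(x,t)^{1/2}+\operatorname{def}(x',t)^{1/2}\big).\tag{8}$$

By (5), there is $c>0$ such that $Q'=cK^2Q$ satisfies $Q_{\xi,t/K}\le Q\le Q'\le Q_{\xi,Kt}$ for both $\xi=x$ and $\xi=x'$. Enlarge $\mathcal G$ to $\mathcal F$ by adding an observation of precision $Q'-Q$. By Pythagoras,
$$\|\mathbb E[U\mid\mathcal F,W]-A(W)\|_2^2\le\operatorname{def}(x,t),\qquad\|\mathbb E[U\mid\mathcal F,W']-A^*(W')\|_2^2\le\operatorname{def}(x',t).$$

The linear form $q\mapsto q(x')-q(x)$ is bounded by $CK^{-1}Q'(q)^{1/2}$. So $W'-W=p(x')-p(x)$ is within $C/K$ in $L^2$ of an $\mathcal F$-measurable variable. Since $A$ and $A^*$ are Lipschitz, $R$ is within $C/K$ of a $\sigma(\mathcal F,W)$-measurable variable. It is also within $C/K$ of a $\sigma(\mathcal F,W')$-measurable one. Consequently
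$$|\langle R,U-A(W)\rangle|\le C\big(K^{-1}+\operatorname{def}(x,t)^{1/2}\big),$$
$$|\langle R,U-A^*(W')\rangle|\le C\big(K^{-1}+\operatorname{def}(x',t)^{1/2}\big).$$
The two inner products differ by $\mathbb E|R|^2$. This proves (8).

Now put $q=\tilde p-p$, $\ell=q(x')-q(x)$, and
$$\tilde W'=W+\tilde p(x')-\tilde p(x)=W'+\ell.$$
The variable $\tilde R=A(W)-A^*(\tilde W')$ has the same law as $R$. Moreover $(A_1^*)'(W')=-\mathfrak c+O(|R|)$. Taylor's formula gives
$$R_1-\tilde R_1=A_1^*(W'+\ell)-A_1^*(W')=(-\mathfrak c+O(|R|))\,\ell+O(\ell^2).$$
Since $R$ is bounded, it follows that
$$|\mathfrak c\,\ell|\le C(|R|+|\tilde R|+\ell^2).$$

Consider the event where $\mathfrak c>\varepsilon$ and $Q(q)^{1/2}\le c\varepsilon/\varepsilon_1$, with $c$ small. By (5), $|\ell|\le Cc\varepsilon$ there, so the term $\ell^2$ can be absorbed. Thus $|\ell|\le C(|R|+|\tilde R|)/\varepsilon$ on this event, for each choice of $x'$. Lagrange interpolation gives
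$$Q(q)\le C\varepsilon_2^{-2r}\sum_{l=1}^r|q(x_l)-q(x)|^2.$$
Together with (8), this bounds the contribution of the event to $S_\varepsilon$ as required. By (7), the event $Q(q)^{1/2}>c\varepsilon/\varepsilon_1$ contributes at most $C\varepsilon_1^2/\varepsilon^2$. ∎

The next lemma says that if $S_\varepsilon$ is small at most scales and $p$ is hard to guess, then $\mathcal I$ is small.

**Lemma 4.** Fix $x$, $\delta>0$ and $n\ge1$, and put $t_i=2^i\delta$. Suppose $Q_{x,\delta}(p)\le C_1$. Let $\mathcal E$ be an event determined by $\omega$, and let $0<\varpi<1$. Assume that every random polynomial $\hat p$ that is conditionally independent of $\omega$ given $(L,W_x)$ satisfies
$$P\big(\mathcal E,\ |\hat p(x)-p(x)|\le n,\ Q_{x,t_n}(\hat p-p)\le n^2\big)\le\varpi.\tag{9}$$
Then
$$\mathcal I(x)\le\varepsilon+2P(\mathcal E^c)+\frac C{n^2}+\frac{C}{\log(1/\varpi)}\Big(1+C_1+\sum_{i<n}S_\varepsilon(x,t_i)\Big).$$

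*Proof.* Take observations $O_0,\dots,O_n$ with independent noises, such that $(O_0,\dots,O_i)$ has precision $Q_{x,t_i}$. Put $\mathcal H_i=\sigma(L,W_x,O_0,\dots,O_i)$. Then $X_i=\mathbb E[U\mid\mathcal H_i]$ is a bounded martingale. The variable $\mathfrak c$ at scale $t_i$ is $\mathfrak c_i=X_{i,1}^2-X_{i,2}\le2$.

Let $T$ be the first $i<n$ with $\mathfrak c_i\le\varepsilon$, and let $T=n$ if there is none. Optional stopping, Jensen's inequality and $\mathbb EU_2=0$ give
$$\mathcal I(x)\le\mathbb EX_{T,1}^2=\mathbb E\mathfrak c_T\le\varepsilon+2P(T=n).\tag{10}$$

Let $\mathcal O$ be the list of observations, with those after time $T$ replaced by blanks. Write $\mathrm{MI}$ for mutual information. For an observation of precision $Q$, the standard Gaussian channel bound is
$$\mathrm{MI}(\omega;O)\le\tfrac12\mathbb EQ(p-\mathbb Ep)=\tfrac14\mathbb EQ(\tilde p-p),$$
where $\tilde p$ is an independent copy of $p$. The observation $O_{i+1}$ has precision at most $4^rQ_{x,t_i}$. It is revealed only on the $\mathcal H_i$-measurable event $\{T>i\}\subset\{\mathfrak c_i>\varepsilon\}$. Apply the bound conditionally on $\mathcal H_i$ and use the chain rule:
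$$\mathrm{MI}(\omega;\mathcal O\mid L,W_x)\le C_1+C\sum_{i<n}S_\varepsilon(x,t_i).\tag{11}$$

The least squares estimate from $O_0,\dots,O_n$ determines a polynomial up to an additive constant. Its $Q_{x,t_n}$-error has the $\chi^2$ law with $r$ degrees of freedom. Choose the constant so that its value at $x$ is $W_x$. Let $\hat p$ be this polynomial if $T=n$, and $0$ otherwise. Then $\hat p$ is a function of $(L,W_x,\mathcal O)$. For this $\hat p$, the event in (9) has probability
$$s\ge P(T=n)-P(\mathcal E^c)-Cn^{-2}.$$

Now resample $\mathcal O$ conditionally independently of $\omega$ given $(L,W_x)$. By hypothesis, the same event then has probability at most $\varpi$. The relative entropy of the original joint law with respect to the resampled one is the left side of (11). Data processing gives
$$s\log(1/\varpi)\le\mathrm{MI}(\omega;\mathcal O\mid L,W_x)+\log2.$$
Combine this with (10) and (11). ∎

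## 4. Proof of Theorem A

### 4.1 Oscillation at one scale

For a probability measure $\nu$ on $\mathbb R$, put
$$\mathcal N_\delta(\nu)=\sup\Big\{\int\Psi'\,d\nu:\ \Psi\in C^2(\mathbb R),\ |\Psi|\le\delta,\ |\Psi''|\le\delta^{-1}\Big\}.$$
These test functions satisfy $|\Psi'|\le2$. The quantity $\mathcal N_\delta$ is bounded, convex and translation invariant. Also $\mathcal N_\delta\asymp\mathcal N_{\delta'}$ when $\delta\asymp\delta'$.

Write $\zeta_\delta(s)=\delta^{-1}\zeta(s/\delta)$. Let $\Delta_j\nu=\psi_{2^{-j}}*\nu$, $j\in\mathbb Z$, be a Littlewood–Paley decomposition. Here $\psi$ is real and even, and $\hat\psi$ is smooth and supported in an annulus. We need four facts.

**(N1)** If $\zeta$ is a real Schwartz function of mean zero, then $\|\zeta_\delta*\nu\|_1\le C_\zeta\,\mathcal N_\delta(\nu)$.

This follows by duality with $L^\infty$, because $\zeta$ has a Schwartz primitive.

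**(N2)** $\mathcal N_{2^{-n}}(\nu)\le C\sum_j2^{-|j-n|}\|\Delta_j\nu\|_1$.

Indeed, a test function satisfies $\|\Delta_j\Psi'\|_\infty\le C2^{-|j-n|}$ and $\Psi'=\sum_j\Delta_j\Psi'$ uniformly. Now use $\Delta_j=\Delta_j(\Delta_{j-1}+\Delta_j+\Delta_{j+1})$.

**(N3)** Let $\nu$ be supported in $Y$. Let $\Phi$ be $C^2$ on $Y$, with $|\Phi'|\asymp\lambda$ and $|\Phi''|\le C\lambda$. Then $\mathcal N_{\lambda\delta}(\Phi_*\nu)\le C(\mathcal N_\delta(\nu)+\delta)$ for $\delta\le1$.

To see this, rescale to $\lambda=1$ and extend $\Phi$ to $\mathbb R$ with comparable bounds. Let $\beta$ be a mollification of $1/\Phi'$ at scale $\delta$. If $\Psi$ is a test function, then $\beta\cdot(\Psi\circ\Phi)$ is a bounded multiple of one. Its derivative is $\Psi'\circ\Phi+O(\delta)$.

**(N4)** For $\delta=2^{-j}$, $\|\Delta_j(\nu*\nu')\|_1\le C\|(k')_\delta*\nu\|_1\,\mathcal N_\delta(\nu')$.

Since $\hat k$ is smooth and has no zeros, $\psi=k'*\zeta$ for a real Schwartz function $\zeta$ of mean zero. Apply (N1).

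Set
$$\mathcal N(\delta)=\sup_{x\in J}\mathcal N_\delta(\mu_x),\qquad b_j=\int\|\Delta_j\mu_x\|_1\,dm(x).$$

**Lemma 5.** There is $c>0$ such that $\mathcal N(\delta)\le C\int\mathcal N_{\delta^c}(\mu_\xi)\,dm(\xi)+C\delta^c$ for small $\delta$.

*Proof.* Let $\rho=\delta^c$ with $c\le\frac12$, and let $V=V(\delta/\rho)$. By (2) and (N3),
$$\mathcal N_\delta(\mu_x)\le C\sum_{v\in V}P_x[v]\,\mathcal N_\rho(\mu_{\tau_vx})+C\rho.$$
For some $c'>0$ independent of $c$, we have $\kappa_v\le C\delta^{c'}$ on $V$, and
$$|\mathcal N_\rho(\mu_\xi)-\mathcal N_\rho(\mu_{\xi'})|\le C|\xi-\xi'|/\rho+C|\xi-\xi'|^{c'}.$$
If $c$ is small, these bounds and (D3) let us replace $x$ on the right by any $\xi\in J$, changing only $C$. Integrate over $\xi$.

It remains to check that $\sum_{v\in V}m_v\le Cm$. For large $n$, $m_v$ is the sum of the $m_u$ over the words $u\in\mathcal A^n$ ending in $v$. Each $u$ has boundedly many suffixes in $V$, since $\lambda_{wv}\le\theta^{|w|}\lambda_v$. Finally, $\sum_{u\in\mathcal A^n}m_u=m$. ∎

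### 4.2 The main estimate

**Lemma 6.** Under the hypothesis of Theorem A, there are $\eta,c>0$ such that, as $j\to\infty$,
$$b_j\le o(1)\,\mathcal N(2^{-\eta j})+C2^{-cj}.$$

*Proof.* Fix $a$ with $\frac1{r+1}<a<\frac1r$. Put
$$\delta=2^{-j},\qquad n=\lfloor(1-a)j\rfloor,\qquad t_i=2^i\delta,$$
so that $t_n\asymp\delta^a$. The small number $\eta\in(0,a/2)$ will be fixed in Step 3. Constants $C$ appearing in exponents do not depend on $\eta$. Throughout, $j$ is large.

Fix $\omega^0\in\Sigma$ and $y_0\in Y$. For $v\in V=V(\delta^{1-\eta})$ put $z_v=\gamma_{v\omega^0}$. Let $\nu_{v,x}$ be the law, for $\omega\sim P_{\tau_vx}$, of
$$\gamma_{v\omega}(x)-z_v(x)=\int_{\gamma_{\omega^0}(\tau_vx)}^{\gamma_\omega(\tau_vx)}\partial_y\Phi_v(x,y)\,dy.\tag{12}$$
By (2), $\mu_x$ is the average, with weights $P_x[v]$, of the translates of $\nu_{v,x}$ by $z_v(x)$.

For each dyadic interval $I$ of length $t_n$ meeting $J$, choose $x_I\in I\cap J$. In Steps 1–3 we fix $I$ and take $x\in I\cap J$.

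**Step 1: grouping pieces of the same shape.** Let $l$ be minimal with $\theta^l\le\delta^{2\eta}$. For small $\eta$, all words in $V$ are longer than $2l$. Define the label $L(v)$ to consist of the last $2l$ letters of $v$ and the integer $\lfloor\delta^{-1-\eta}\partial_y\Phi_v(x_I,y_0)\rfloor$. There are at most $C\delta^{-C\eta}$ labels.

Suppose $L(v)=L(v')$. Write $v=wu$ and $v'=w'u$ with $|u|=l$. The chain rule and (D2) give
$$\frac{\partial_y\Phi_v(x,y)}{\partial_y\Phi_v(x,y_0)}=(1+O(\theta^l))\,\frac{\partial_y\Phi_u(\tau_wx,y)}{\partial_y\Phi_u(\tau_wx,y_0)}.$$
Since $|\tau_wx-\tau_{w'}x|\le C\theta^l$, these ratios for $v$ and $v'$ agree up to a factor $1+O(\delta^{2\eta})$. The numbers $\partial_y\Phi_v(x,y_0)$ and $\partial_y\Phi_{v'}(x,y_0)$ are $O(\delta^{1-\eta})$. They differ by $O(\delta^{1+\eta})$, by the choice of label and because $|x-x_I|\le C\delta^{2\eta}$. Hence
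$$|\partial_y\Phi_v(x,y)-\partial_y\Phi_{v'}(x,y)|\le C\delta^{1+\eta}.$$

Also $|\tau_vx-\tau_{v'}x|\le C\delta^{2\eta}$. So the variables (12) for $v$ and $v'$ differ by $O(\delta^{1+\eta})$ for each $\omega$. The two laws of $\omega$ differ by $O(\delta^{c\eta})$ in total variation. Therefore
$$\|\Delta_j(\nu_{v,x}-\nu_{v',x})\|_1\le C\delta^{c\eta}.\tag{13}$$

**Step 2: reduction to Fisher information.** Let $\delta p_v$ be the Taylor polynomial of degree $r$ of $z_v$ at $x_I$. Then $|\delta p_v(x)-z_v(x)|\le C\delta^{a(r+1)}$, and $a(r+1)>1$.

Apply §3 with $P=P_{x_I}$, $p=p_v$ and $L=L(v)$, where $v$ is the prefix of $\omega$ in $V$. These data are the same for all $x\in I\cap J$. By (D1), $Q_{x,\delta}(p)\le C$.

In the decomposition of $\mu_x$, replace $P_x[v]$ by $P_{x_I}[v]$, replace $z_v(x)$ by $\delta p_v(x)$, and replace $\nu_{v,x}$ by one representative for each label. By (D3) and (13), this changes $\Delta_j\mu_x$ by $O(\delta^{c\eta})$ in $L^1$. The result is an average over labels of convolutions $\nu*\nu_{v,x}$, where $\nu$ is the law of $\delta p(x)$ given $L$.

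By (4), the average of $\|(k')_\delta*\nu\|_1$ is $\mathbb E|\mathbb E[U_1\mid L,W_x]|\le\mathcal I(x)^{1/2}$. So (N4) and (N3) give
$$\|\Delta_j\mu_x\|_1\le C\,\mathcal I(x)^{1/2}\,\mathcal N(\delta^\eta)+C\delta^{c\eta}.$$
It remains to prove that $\int\mathcal I\,dm\to0$.

**Step 3: the polynomial is hard to guess.** Suppose $\hat p$ satisfies the two inequalities inside (9). By (D1), the $r$-jet of $\delta\hat p$ at $x$ differs from $\mathbf j(x,\omega)$ by at most
$$C\big(n\delta^{1-ar}+\delta^a+\delta^{(1-\eta)/(r+1)}\big)\le\rho:=\delta^{c_2}.$$
Here $c_2>0$ depends only on $a$ and $r$. Let $\mathcal E=\{\omega:(x,\omega)\in\mathcal E_\rho\}$, with $\mathcal E_\rho$ from Lemma 2.

We have $|p(x)-Z/\delta|\le C\delta^{-\eta}$. So the density of $W_x$ given $\omega$ is at most $k^*(w-Z/\delta)$, where
$$k^*(s)=\sup_{|s'|\le C\delta^{-\eta}}k(s+s'),\qquad\int k^*\le C\delta^{-\eta}.$$
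Let $\hat p$ be conditionally independent of $\omega$ given $(L,W_x)$, with conditional law $\Theta(\cdot\mid L,W_x)$. Since $P_{x_I}\le CP_x$, the probability in (9) is at most
$$C\sum_{\text{labels }\ell}\int\!\!\int\mathbb E_{P_x}\Big[k^*(w-Z/\delta)\,1_{\mathcal E}\,1_{\{|\mathbf j-\operatorname{jet}_x(\delta\hat p)|\le\rho\}}\Big]\,\Theta(d\hat p\mid\ell,w)\,dw.$$
Condition on $Z$ and use Lemma 2. For $m$-almost every $x$, this is at most $C\delta^{-C\eta}\rho^{c_1}$.

Now fix $\eta$ so small that (9) holds with $\varpi=\delta^{c_1c_2/2}$ for large $j$. Then $\log(1/\varpi)\asymp n$, and $\int P(\mathcal E^c)\,dm\le C\,\mathbb P(\mathcal E_\rho^c)\to0$. Lemma 4 gives, for each fixed $\varepsilon$,
$$\int\mathcal I\,dm\le\varepsilon+o(1)+\frac Cn\sum_{i<n}\int S_\varepsilon(x,t_i)\,dm(x).\tag{14}$$

**Step 4: averaging the shear estimate.** Let $K$ be the power of two with $n\le K<2n$. By (6), uniformly in $x$,
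$$\frac1n\sum_{i<n}\operatorname{def}(x,t_i)^{1/2}\le\Big(\frac{4\log_2K}n\Big)^{1/2}\to0.$$

Fix $\varepsilon_1\in2^{-\mathbb N}$ and $0<\varepsilon_2<\varepsilon_1$. For each $i<n$, choose a dyadic interval $I'$ of length $\varepsilon_1t_i$ with probability $m(I')$. Then choose $x_0,\dots,x_r$ independently from $m$ conditioned on $I'$. Each point has law $m$. All of them lie in the same $I$, so they share the same $P$, $p$ and $L$.

By Lemma 1, the probability that two of the points are closer than $\varepsilon_2t_i$ is at most
$$C(\varepsilon_2/\varepsilon_1)^c\sum_{I'}m(3I')\le C(\varepsilon_2/\varepsilon_1)^c.$$
Use (7) in that case and Lemma 3 otherwise. This gives
$$\limsup_{j\to\infty}\frac1n\sum_{i<n}\int S_\varepsilon(x,t_i)\,dm(x)\le C(\varepsilon_2/\varepsilon_1)^c+C\varepsilon_1^2/\varepsilon^2.$$
Insert this in (14). Let $\varepsilon_2\to0$, then $\varepsilon_1\to0$, then $\varepsilon\to0$. We obtain $\int\mathcal I\,dm\to0$. ∎

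### 4.3 Conclusion

Put $\mathcal N^*(u)=\sup_{\delta\le2^{-u}}\mathcal N(\delta)$. The $b_j$ are bounded. Lemma 5, (N2) and Lemma 6 therefore give a fixed $c\in(0,1)$ with
$$\mathcal N^*(u)\le o(1)\,\mathcal N^*(cu)+C2^{-cu}\qquad(u\to\infty).$$
For large $u$ this implies $u^3\mathcal N^*(u)\le\frac12(cu)^3\mathcal N^*(cu)+1$. Hence $\mathcal N^*(u)=O(u^{-3})$.

By (N1), $\|\Delta_j\mu_x\|_1\le Cj^{-3}$ for all $j\ge1$ and all $x\in J$. This is summable, so $\mu_x$ has a density $\varrho_x$. Moreover $\varrho_x$ is within $Cj^{-2}$ in $L^1$ of its low-frequency part at level $j$, which is bounded by $C2^j$. It follows that
$$\mu_x\{\varrho_x>s\}\le C(\log s)^{-2}\qquad(s\ge2,\ x\in J).\tag{15}$$

In particular, the sets $\{\varrho_x>0\}$ have length bounded below uniformly in $x$. By (2), $\{\varrho_x>0\}$ contains $\Phi_v(x,\{\varrho_{\tau_vx}>0\})$ up to a null set, for every $v$. By (D2), it therefore has positive lower density at every point of $\Lambda_x$. The Lebesgue density theorem shows that $\varrho_x>0$ almost everywhere on $\Lambda_x$. This proves Theorem A. ∎

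## 5. Proof of Theorem B

**Part 1.** By (1), the upper local dimension of $\mu_x$ is at most $\min\{1,h/\chi_s\}$ almost everywhere. If the hypothesis of Theorem A holds, the local dimension is one and part 1 follows.

Otherwise, $(T_r)$ implies that $\omega_1$ is almost surely a function of $(x,Z)$. We show that the lower local dimension of every $\mu_x$ is then at least $h/\chi_s$ almost everywhere. This forces $h\le\chi_s$ in this case and completes part 1.

Fix $\varepsilon>0$. The laws of $(x,Z)$ on the events $\{\omega_1=i\}$ are mutually singular. So there are open sets $\mathcal U_i\subset\mathbb R^2$, at positive distance from each other, with $\mathbb P((x,Z)\in\mathcal U_{\omega_1})>1-\varepsilon$. Call a time $k$ *bad* if $F^k(x,\omega)$ is outside this open event.

Fix any $x\in J$. Let $\Omega_{n_0}$ be the set of $\omega$ such that, for all $n\ge n_0$, at most $\varepsilon n$ times $k<n$ are bad, and
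$$P_x[\omega|n]\le e^{-(h-\varepsilon)n},\qquad\lambda_{\omega|n}\ge e^{-(\chi_s+\varepsilon)n}.$$
By equidistribution, $P_x(\Omega_{n_0})\to1$.

For large $n$, consider the $\omega\in\Omega_{n_0}$ for which $\gamma_\omega(x)$ lies in a given ball of radius $e^{-(\chi_s+2\varepsilon)n}$. If two of them share their first $k<n$ letters, their values of $Z\circ F^k$ differ by at most $Ce^{-\varepsilon n}$. They therefore share the next letter, unless $k$ is bad for one of them.

Thus $\omega|n$ is determined by the bad times and the letters that follow them. There are at most $e^{\varepsilon'n}$ possibilities, where $\varepsilon'\to0$ as $\varepsilon\to0$. So the image of $P_x|_{\Omega_{n_0}}$ gives the ball mass at most $e^{-(h-\varepsilon-\varepsilon')n}$. By differentiation of measures, this image and $\mu_x$ have the same lower local dimension at almost every point of the image. Let $n_0\to\infty$ and $\varepsilon\to0$.

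**Part 2.** If $s>t_*$, then $\sum_v\lambda_v^s<\infty$, so $\#V(\rho)\le C_s\rho^{-s}$. This bounds the upper box dimension.

For the lower bound, pass to the system $\{\tau_v,\Phi_v\}_{v\in\mathcal A^n}$. It has the same curves and satisfies $(T_r)$. If $\mathcal P(s,u)=0$, then $\sum_{|v|=n}\lambda_v^s\kappa_v^u\asymp1$ by (D2). Take constant weights proportional to $\lambda_v^s\kappa_v^u$. Their entropy and exponents satisfy
$$h=s\chi_s+u\chi_u+O(1),\qquad\chi_s\asymp\chi_u\asymp n.\tag{16}$$
With $(s,u)=(t_*,0)$ we get $h/\chi_s\to t_*$. Part 1 gives the lower bound.

**Part 3.** By (16), some iterate has weights with $h>\chi_s$. Work with any such weights. The proof of part 1 shows that Theorem A and (15) apply. In particular, $\Lambda_x$ has positive length.

For $v=\omega|n$, formula (2) gives
$$P_x([v]\mid Z)=\frac{P_x[v]\;\varrho_{\tau_vx}(Z\circ F^n)}{|\partial_y\Phi_v(x,Z\circ F^n)|\;\varrho_x(Z)}.$$
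By (15) and Borel–Cantelli, $\varrho_{\tau_vx}(Z\circ F^n)\le e^{o(n)}$ almost surely. Hence
$$P_x([\omega|n]\mid Z)\le e^{-(h-\chi_s)n+o(n)}.\tag{17}$$
So for Lebesgue-almost every $y\in\Lambda_x$, the compact set of prehistories carries a nonatomic probability measure. It therefore has the cardinality of the continuum.

Now let $r=1$. Suppose $\gamma_{v\omega}(x)=\gamma_{v\omega'}(x)$ and $\omega_1\ne\omega_1'$. The chain rule, $(T_1)$ and compactness give
$$|\gamma'_{v\omega}(x)-\gamma'_{v\omega'}(x)|=|\partial_y\Phi_v|\,|\tau_v'(x)|\,|(\gamma'_\omega-\gamma'_{\omega'})(\tau_vx)|\asymp\lambda_v\kappa_v.\tag{18}$$
By (1), (17), (18) and the mass distribution principle, the set of slopes at almost every $y\in\Lambda_x$ has dimension at least $(h-\chi_s)/(\chi_s+\chi_u)$. For the weights in (16) with $(s,u)=(1+d_*,d_*)$, this ratio tends to $d_*$.

Conversely, by (18) the slopes at $y$ are covered by sets of diameter $C\lambda_v\kappa_v$, indexed by the $v\in\mathcal A^n$ with $y\in\Phi_v(x,Y)$. For $u>d_*$, the integral over $y$ of the sum of the $u$-th powers of these diameters is at most $C\sum_{|v|=n}\lambda_v^{1+u}\kappa_v^u$. This tends to zero exponentially. So the dimension is at most $d_*$ almost everywhere. ∎

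## 6. Proof of Theorem C

**Condition $(T_1)$.** On $Y$, the four fibre maps differ by at most $4\alpha^2\le0.004\alpha$ from
$$\tfrac12+\tfrac y2,\qquad\alpha+\tfrac y2,\qquad1-\tfrac y2,\qquad\tfrac y2,$$
and the fourth fixes $0$. Put $Y_1=[0.9\alpha,\,1+0.1\alpha]$ and $Y_2=[0,\,1-0.4\alpha]$. Checking endpoints shows that $G(x,Y_i)\subset Y_j$ for $x\in I_{ij}$. Hence $\Lambda_x\subset Y_j$ for $x\in I_j$.

For $x\in I_2$ it follows that $\gamma_{1\omega}(x)\ge\frac12-0.06\alpha$ and $\gamma_{2\omega'}(x)\le\frac12-0.19\alpha$. So curves with different first letters do not meet over $I_2$.

Differentiating the recursion gives
$$\gamma'_{i\omega}(x)=\tau_i'(x)\big(\partial_xG+\partial_yG\cdot\gamma'_\omega(\tau_ix)\big).$$
Since $0<\tau_i'\le\frac1{10}$, all slopes have modulus at most $\frac15$. Now $\psi_1'$ is close to $1$ and $\psi_2'$ is close to $-1$. Therefore
$$\gamma'_{1\omega}(x)>0>\gamma'_{2\omega'}(x)\qquad(x\in I_1).\tag{19}$$
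This proves $(T_1)$.

**Applying Theorem B.** The sum $\sum_{|v|=n}\lambda_v^t$ is comparable to the norm of the $n$-th power of the matrix in the statement. This identifies $t_*$. The sign of $t_*-1$ is that of $s_2s_3-(1-s_1)(1-s_4)$.

Every neighbourhood of a point in a fibre contains an affine copy of a whole fibre. So the stable dimension equals $\dim_H\Lambda_x$. Theorem B now proves everything except that the length is zero when $t_*=1$.

**The case $t_*=1$.** Let $(w_1,w_2)$ be a positive right eigenvector of the matrix at $t=1$, and put $w=w_j$ on $I_j$. The weights
$$\pi_i(x)=|\partial_y\varphi_i|\,w(\tau_ix)/w(x)$$
sum to one and are constant on each $I_j$.

The fibre $\Lambda_x$ depends continuously on $x$ in the Hausdorff metric. So $\mathcal L(x)=\operatorname{Leb}(\Lambda_x)/w(x)$ is upper semicontinuous on $J$. It satisfies $\mathcal L(x)\le\sum_i\pi_i(x)\mathcal L(\tau_ix)$. The set where it is maximal is closed and invariant under both $\tau_i$, and hence equals $J$. Thus $\mathcal L$ is constant.

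Suppose the constant is positive. Then equality holds above, so the pieces $\Phi_v(x,\Lambda_{\tau_vx})$ belonging to disjoint cylinders overlap in null sets. Each piece has length $P_x[v]\operatorname{Leb}(\Lambda_x)$. Hence $\mu_x$ is normalized Lebesgue measure on $\Lambda_x$, and almost every point has exactly one prehistory.

We claim that some fibre contains an interval. Let $y$ be a density point of some $\Lambda_x$. The pieces with $v\in V(\rho)$ have length and diameter comparable to $\rho$, so boundedly many meet $B(y,\rho)$. Rescale this ball to $(-1,1)$ and let $\rho\to0$ along a subsequence. In the limit, finitely many affine images of fibres cover $(-1,1)$. By Baire's theorem, some $\Lambda_\xi$ with $\xi\in J$ contains an open interval $\mathcal U$.

Let $0\le\Psi\in C_c^\infty(\mathcal U)$, and consider the $C^1$ function
$$x\mapsto\int\Psi(\gamma_\omega(x))\,dP_\xi(\omega).$$
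For $x\in J$ near $\xi$, it equals $\operatorname{Leb}(\Lambda_\xi)^{-1}\int_{\Lambda_x}\Psi$. Among such $x$ it is therefore maximal at $\xi$. The Cantor set $J$ accumulates at $\xi$ from at least one side. So the derivative at $\xi$ has a weak sign that does not depend on $\Psi$.

This derivative is a positive multiple of $\int\Psi'(y)\,\mathfrak s(y)\,dy$, where $\mathfrak s(y)$ is the almost everywhere unique slope at $(\xi,y)$. Hence $\mathfrak s$ agrees almost everywhere on $\mathcal U$ with a monotone function.

Choose a word $v$ ending in $1$ whose piece lies in $\mathcal U$. By continuity and the full support of $P_\xi$, the product
$$(\gamma_\omega-\gamma_{\omega'})(\gamma'_\omega-\gamma'_{\omega'})$$
has a constant weak sign at $\xi$ for all $\omega,\omega'\in[v]$. Since $\partial_y\Phi_v$ is locally constant, the product has a constant weak sign at $x=\tau_v\xi\in I_1$ for all $\omega,\omega'\in\Sigma$.

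However, at this $x$ the sequences $2^\infty$, $12^\infty$ and $212^\infty$ give the heights
$$\alpha,\qquad\tfrac12+\tfrac\alpha2,\qquad\tfrac12+\tfrac{3\alpha}4,$$
each up to an error of $8\alpha^2$. These heights are strictly increasing. By (19), the corresponding slopes have signs $-,+,-$. This is a contradiction, so $\mathcal L=0$. ∎

## 7. Proof of Theorem D

Cut the circle at a fixed point of $g$. This puts $f$ in the setting of §1.2, with $D=J=[0,1]$, for every $r$. The curves $\gamma_\omega$ extend to real analytic functions on the universal cover $\mathbb R$, because the defining limits converge uniformly on a complex neighbourhood (see [LR, §2.2]).

Suppose $(T_r)$ fails for every $r$. For each $r$, consider the triples $(x,\omega,\omega')$ with $\omega_1\ne\omega_1'$ and equal $r$-jets. These form a decreasing sequence of nonempty compact sets. By analyticity, a point of their intersection gives two different backward orbits with the same unstable curve. We show that the attractor is then a graph.

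Let $b=\deg g$. The map $g$ is topologically conjugate to $x\mapsto bx$. This identifies its backward orbits with the compact group
$$\mathbb S=\{(x_k)_{k\ge0}:\ x_k\in\mathbb T,\ bx_{k+1}=x_k\}.$$
The character group is $\mathbb Z[1/b]$, and multiplication by $b$ is an automorphism of $\mathbb S$. The subgroup $\mathbb K=\{x_0=0\}$ has annihilator $\mathbb Z$.

Let $\Gamma:\mathbb S\to Y$ be the continuous function giving the height determined by a backward orbit. In the conjugated coordinate,
$$\Gamma(bs)=G(x_0(s),\Gamma(s)).$$
The coincidence of two unstable curves gives $e\in\mathbb K\setminus\{0\}$ with $\Gamma(s+e)=\Gamma(s)$ on a coset of the dense line $\{(t/b^k)_k:t\in\mathbb R\}$. By continuity, this holds on all of $\mathbb S$.

For $d\in\mathbb K$, let $\mathcal U_d=\{s:\Gamma(s+d)>\Gamma(s)\}$. Each of these open sets is invariant under translation by $e$. Since $\partial_yG$ has constant sign, $b^n\mathcal U_d=\mathcal U_{b^nd}$ for even $n\ge0$. So $\mathcal U_d$ is invariant under translation by $b^{-n}e$ for all such $n$.

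These elements generate a dense subgroup. Otherwise some character $\xi\ne0$ annihilates all of them. Then $e$ is annihilated by $\xi\mathbb Z[1/b]+\mathbb Z$. This group is all of $\mathbb Z[1/b]$, because the quotient $\mathbb Z[1/b]/\xi\mathbb Z[1/b]$ is generated by $1$. That would force $e=0$.

Thus $\mathcal U_d$ is either empty or all of $\mathbb S$. It omits a maximum point of $\Gamma$, so it is empty. As this holds for every $d\in\mathbb K$, the function $\Gamma$ depends only on $x_0$. The attractor is therefore a graph. This proves the first assertion.

Finally, let $m=w(x)\,dx$ be the absolutely continuous invariant probability measure of $g$. Its density $w$ is positive and Lipschitz. Take $\pi_i(x)=w(\tau_ix)|\tau_i'(x)|/w(x)$. The SRB measure is $\mu=m(dx)\,\mu_x(dy)$, and
$$h=\int\log|g'|\,dm,\qquad h-\chi_s=\int\log|\det Df|\,d\mu.$$
If the last integral is positive, Theorem B shows that every $\mu_x$ is absolutely continuous. Hence so is $\mu$. ∎
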